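\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\sM}{\mathscr M}
\newcommand{\sN}{\mathscr N}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
\newcommand{\hvol}{\widehat{\vol}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

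\title{K-moduli of prime Fano threefolds of genus nine and ten}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the K-moduli stacks of prime Fano threefolds of genus $9$ and $10$ are smooth, that their boundaries are divisors, and that a general member of every boundary component has a single node. As a consequence, each of the two K-moduli spaces is the Proj of the ring of CM sections on the stack of threefolds with at most one node. We also show that every smoothable K-semistable Fano threefold of degree at least $18$ has compound Du Val singularities and unobstructed deformations.
\end{abstract}

\maketitle

\section{Introduction}

The K-moduli theorem compactifies the moduli of K\"ahler--Einstein Fano manifolds by adding singular K-polystable Fano varieties; see \cite{Xu}. It does not say which singular varieties are added. For threefolds, the question is particularly natural for the \emph{prime} ones, those with $\Pic X=\Z\cdot K_X$. Their degree is $(-K_X)^3=2g-2$, where the genus $g$ lies in $\{2,\dots,10,12\}$.

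Kaloghiros, Liu, Petracci and Zhao \cite{KLPZ} recently treated genus $12$. They showed that the boundary is purely divisorial, with four components whose general members are one-nodal. In that degree, K-semistability forces hypersurface singularities, by Liu's theorem on local volumes \cite{Liu25}. That theorem gives the same conclusion in every degree $\ge22$, and Liu and Zhao \cite{LZ} had shown that smoothable K-semistable threefolds of degree $\ge20$ are Gorenstein. All the other prime families lie below both thresholds.

Here we treat the next two, of degrees $18$ and $16$. Let $\sM^K_g$ be the closure of the locus of smooth prime Fano threefolds of genus $g$ in the K-moduli stack $\sM^K_{3,2g-2}$, and let $\overline M^K_g$ be its good moduli space. The \emph{boundary} of $\sM^K_g$ is the locus of singular threefolds.

\begin{theorem}\label{main}
Let $g\in\{9,10\}$.
\begin{enumerate}
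\item Every member of $\sM^K_g$ has at worst compound Du Val (cDV) singularities, and $\sM^K_g$ is a smooth connected component of $\sM^K_{3,2g-2}$.
\item The boundary has pure codimension one, and a general member of each of its components has exactly one singular point, which is a node.
\item The factorial one-nodal threefolds give one boundary component. Any other component comes from one of the two families of non-factorial one-nodal threefolds of genus $g$.
\end{enumerate}
\end{theorem}

So every singular K-semistable degeneration deforms to a one-nodal threefold, and there are at most three boundary components. We do not decide whether general members of the non-factorial families are K-semistable. The following description of the moduli space holds in either case. Let $\sN_g$ be the stack of smooth prime Fano threefolds of genus $g$ together with their one-nodal Fano degenerations. No stability condition enters its definition.

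\begin{theorem}\label{proj}
For $g\in\{9,10\}$ there is an isomorphism
\[
\overline M^K_g\ \simeq\ \Proj\bigoplus_{m\ge0}H^0\big(\sN_g,\lambda_{\rm CM}^{\otimes m}\big).
\]
\end{theorem}

Part (1) of Theorem \ref{main} is a special case of a result valid for every Picard rank.

\begin{theorem}\label{general}
Let $X$ be a K-semistable $\Q$-Fano threefold of degree at least $16$. Suppose that $X$ has a $\Q$-Gorenstein smoothing whose smooth fibres are not quartic double solids. Then $X$ has at worst cDV singularities, $-K_X$ is very ample, and $\Ext^2(\Omega^1_X,\cO_X)=0$.
\end{theorem}

The condition on the smooth fibres is automatic in degree $\ge18$. Some bound on the degree is necessary, by the obstructed examples of \cite{KP21}.

\subsection*{Sketch of Proof}
Local volumes alone do not exclude non-cDV points in degrees $16$ and $18$: the anticanonical cone over $\PP^1\times\PP^1$ has volume $8$. In Section \ref{sec:sing} we use anticanonical divisors of high multiplicity to bound the volume function beyond the range seen by the local estimate. Curves of singularities do survive. In Section \ref{sec:def} we show that they carry no obstructions to deformation.

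In Section \ref{sec:bdry} we deduce from Mukai's classification that the smooth members form an \emph{affine} open subset of the Hilbert scheme. The boundary is therefore a divisor; this step works for $7\le g\le10$. It remains to study a general member of a divisor. If it is not terminal and factorial, a count of moduli shows that it has a crepant resolution of Picard rank two, and Mori's classification of extremal rays finishes the proof.

\section{Preliminaries}

We work over $\C$. For a $\Q$-Fano threefold $X$ we write $H=-K_X$ and $V=H^3=2g-2$. Pull-backs of $H$ are also denoted by $H$.

\subsection{K-stability and local volumes}
For a divisorial valuation $v$ with log discrepancy $A(v)$, put
\[
S(v)=\frac1V\int_0^\infty\vol(H-tv)\,dt .
\]
The variety $X$ is K-semistable if and only if $A(v)\ge S(v)$ for all $v$. This is an open condition. Families of K-semistable varieties over a punctured curve have K-semistable fillings after finite base change, and the CM line bundle descends to an ample $\Q$-line bundle on the good moduli space. For these facts see \cite{Xu}. The stacks $\sM^K_g$ are non-empty by \cite{Book}.

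If $X$ is K-semistable and $A(E)=S(E)$ for a prime divisor $E$ over $X$, then $\Proj\gr_ER(X,H)$ is a klt Fano degeneration of $X$ \cite[Theorem 4.1]{BX}.

\begin{theorem}\label{local}
Let $x\in X$ be a klt threefold singularity, with local volume $\hvol(x,X)$.
\begin{enumerate}
\item If $X$ is a K-semistable $\Q$-Fano threefold, then $\hvol(x,X)\ge27V/64$ \textup{\cite{Liu18}}.
\item A quasi-\'etale Galois cover of germs of degree $m$ multiplies the local volume by $m$ \textup{\cite{XZ}}.
\item A smooth point has volume $27$, and a singular point has volume at most $16$ \textup{\cite{LX}}.
\item If $\hvol(x,X)\ge9$, then $x$ is a hypersurface or a quotient singularity \textup{\cite{Liu25}}.
\end{enumerate}
\end{theorem}

Suppose that $X=\{f=0\}\subset\C^4$ is klt, and give the coordinates positive weights $w_i$. The induced graded sequence of ideals has multiplicity $\wt(f)/\prod w_i$. By inversion of adjunction, its log canonical threshold is at most $\sum w_i-\wt(f)$. Hence, by \cite{Liu18},
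\begin{equation}\label{weights}
\hvol(0,X)\le\Big(\sum w_i-\wt(f)\Big)^3\,\frac{\wt(f)}{\prod w_i}.
\end{equation}
In particular, the volume is at most
\begin{itemize}
\item $32/m$ if $f=xy-G(z,w)$ with $\mult G=m$, using weights $(m,m,2,2)$;
\item $27/4$ if the quadratic part of $f$ has rank one, using $(3,2,2,2)$;
\item $3$ if $\mult f\ge3$.
\end{itemize}

\subsection{Gorenstein Fano threefolds}

\begin{theorem}[\cite{Reid,JR,PCS}]\label{anticanonical}
Let $X$ be a Gorenstein canonical Fano threefold with $g\ge9$. Then $h^0(H)=g+2$, a general member of $|H|$ is a K3 surface with Du Val singularities, and one of the following holds.
\begin{enumerate}
\item $|H|$ has base points and maps $X$ to a surface scroll of degree $g$.
\item $|H|$ defines a double cover of a threefold scroll of degree $g-1$.
\item $H$ is very ample, and the quadrics containing $X$ cut out a fourfold scroll of degree $g-2$. On the corresponding $\PP^3$-bundle over $\PP^1$, with fibre $F$, the strict transform of $X$ has class $3H-(g-4)F$.
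\item $H$ is very ample, and $X$ is an intersection of quadrics.
\end{enumerate}
Here a scroll is a rational normal scroll, possibly a cone.
\end{theorem}

\begin{theorem}[{\cite[\S4.4, \S5.3]{KM}, \cite{Sally}}]\label{noncdv}
Let $x\in X$ be a Gorenstein canonical threefold point of multiplicity $k$ which is not cDV. If $k=2$, it has an equation $x_1^2+G(x_2,x_3,x_4)$ with $\mult G\ge4$. If $k\ge3$, its tangent cone is Cohen--Macaulay with Hilbert series
\[
\frac{1+(k-2)t+t^2}{(1-t)^3},
\]
so its embedding dimension is $k+1$, and the blow-up of $x$ is normal and crepant. No crepant divisor has a cDV point as its centre.
\end{theorem}

A smooth weak Fano threefold is \emph{semi-Fano} if its anticanonical morphism contracts no divisor to a point.

\begin{theorem}\label{weak}
\leavevmode
\begin{enumerate}
\item A $\Q$-factorial Gorenstein terminal weak Fano threefold has unobstructed deformations and is smoothable \textup{\cite{Min}}.
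\item Let $Y$ be semi-Fano. Then $H^i(Y,T_Y)=0$ for $i\ge2$. If $Y$ and $S\in|-K_Y|$ are very general in their deformation family, then $\Pic(Y)_\Q\to\Pic(S)_\Q$ is surjective \textup{\cite{Bea,CHNP}}.
\end{enumerate}
\end{theorem}

For a semi-Fano threefold of degree $2g-2$, Riemann--Roch now gives
\begin{equation}\label{moduli}
h^1(T_Y)-h^0(T_Y)=h^{1,2}(Y)-\rho(Y)+19-g .
\end{equation}

\subsection{Prime Fano threefolds}
For $7\le g\le10$, let $\Sigma_g$ be the Mukai variety of genus $g$ in its minimal embedding. It is homogeneous under a semisimple group $G_g$.

\begin{theorem}[\cite{Muk,BKM}]\label{mukai}
Let $7\le g\le10$. Every factorial terminal Fano threefold of genus $g$ with Picard group $\Z\cdot H$ is a dimensionally transverse linear section of $\Sigma_g$. Every isomorphism between two smooth such sections is induced by an element of $G_g$.
\end{theorem}

Smooth prime Fano threefolds have $h^{1,2}=3$ for $g=9$ and $h^{1,2}=2$ for $g=10$. In each of these two genera, the non-factorial one-nodal degenerations form two irreducible families \cite{CKMS,KuP}. A one-nodal degeneration is factorial exactly when its vanishing cycle is non-zero in rational homology.

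\section{Singularities of K-semistable limits}\label{sec:sing}

In this section and the next, $X$ satisfies the hypotheses of Theorem \ref{general}. Thus $g\ge9$, and all local volumes of $X$ are at least $27/4$.

\subsection{The anticanonical linear system}
The first lemma uses index one covers as in \cite{LX,LZ}.

\begin{lemma}\label{gor}
The threefold $X$ is Gorenstein, and hence canonical.
\end{lemma}

\begin{proof}
Suppose that $x\in X$ has index $m\ge2$. The index one cover of the total space of the smoothing is a $\mu_m$-equivariant deformation, with parameter $t$, of the index one cover $\tilde x\in\widetilde X$. The action is free where $t\ne0$. If $\tilde x$ were smooth, the fixed point would persist for $t\neq0$. So $\tilde x$ is singular, and Theorem \ref{local} gives $m=2$ and $\hvol(\tilde x,\widetilde X)\ge27/2$. A Gorenstein quotient singularity of order two is a hypersurface. By Theorem \ref{local}(4) and \eqref{weights}, $\widetilde X$ is therefore a hypersurface whose quadratic part has rank at least $3$.

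Write the deformation as $\{\Phi=0\}\subset\C^4\times\C_t$, with a diagonal action and $\Phi$ semi-invariant. By freeness $\Phi(0,t)\not\equiv0$, so $\Phi$ is invariant. A generator of $\omega_{\widetilde X}$ is anti-invariant, and no divisor of $\widetilde X$ is fixed. Hence exactly three coordinates $x_1,x_2,x_3$ are odd; call the fourth $w$. Again by freeness, the zero set of $\Phi(0,0,0,w,t)$ is $\{t=0\}$. So the equation of $\widetilde X$ lies in $(x_1,x_2,x_3)^2$, and $\widetilde X\simeq A_1\times\C$. It follows that $x\in X$ is the quotient singularity $\frac14(1,1,0)$, and then $V=16$.

Let $v$ be the order of vanishing at the origin of the orbifold chart. Then $A(v)=3$ and $\vol(H-tv)\ge16-t^3/4$. The integral of this bound over $[0,4]$ is $48=A(v)V$. In the chart, sections of $H$ are power series whose monomials have degree $\equiv2\pmod4$ in the first two variables. There are nine such monomials of total degree at most $4$, while $h^0(H)\ge11$ by semicontinuity. So some $D\in|H|$ has $v(D)\ge5$. Then $\vol(H-tv)>0$ for $t<5$, which gives $S(v)>A(v)$, a contradiction.
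\end{proof}

\begin{lemma}\label{va}
The divisor $H$ is very ample.
\end{lemma}

\begin{proof}
In case (1) of Theorem \ref{anticanonical}, some hyperplane section of the scroll contains a general ruling with multiplicity at least $\lceil g/2\rceil\ge5$. So $H-5F$ is effective for a prime divisor $F\subset X$. Then $\vol(H-tF)\ge(1-t/5)^3V$ and $S(F)\ge5/4$.

In case (2), the rulings define a pencil on a resolution of $X$ whose fibre $F$ is nef with $H^2\cdot F=2$. By Siu's inequality $\vol(H-tF)\ge V-6t$, so a component of a general fibre has $S\ge V/12>1$. Both cases contradict K-semistability.
\end{proof}

\subsection{Points which are not cDV}

\begin{lemma}\label{trig}
Every non-cDV point $x\in X$ has multiplicity $k$ with $3\le k\le g-1$.
\end{lemma}

\begin{proof}
If $k=2$, the weights $(2,1,1,1)$ give $\hvol(x,X)\le2$. So $k\ge3$, and $k\le g$ because $X\subset\PP^{g+1}$.

Suppose that $k=g$. The tangent space at $x$ is all of $\PP^{g+1}$, so every quadric containing $X$ is a cone with vertex $x$. But $X$ is not such a cone, since $k<\deg X$. Hence we are in case (3) of Theorem \ref{anticanonical}. The scroll has type $a=(a_0,\dots,a_3)$ with $0=a_0\le\dots\le a_3$ and $|a|:=\sum a_i=g-2$. Let $t_0,t_1,x_0,\dots,x_3$ be Cox coordinates on the $\PP^3$-bundle, and let $X'=\{f=0\}$ be the strict transform of $X$.

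Give $t_0,t_1,x_i$ the weights $\tau,0,u_i$. This filters
\[
R_m=H^0(mH)\big/f\cdot H^0\big((m-3)H+(g-4)F\big),
\]
the sections being taken on the $\PP^3$-bundle. A monomial $x^I$ contributes $\tau e(e+1)/2+(e+1)\,u\cdot I$ to the total weight of $H^0(mH+bF)$, where $e=a\cdot I+b$. Moreover
\[
\sum_{|I|=m}u\cdot I\sim\frac{m^4}{24}|u|,\qquad
\sum_{|I|=m}(a\cdot I)(u\cdot I)\sim\frac{m^5}{120}\big(|a||u|+a\cdot u\big).
\]
Subtracting, we obtain the total weight of $R_m$. For any valuation $v$ that dominates this filtration, the result is
\begin{equation}\label{scroll}
4V\cdot S(v)\ \ge\ \frac\tau2\,(g^2-4+3\,a\cdot a)+V|u|+3\,a\cdot u-(g-2)\wt(f).
\end{equation}

First let $v$ be the order along a component of a general fibre $X'\cap\{t_0=0\}$. Then $A(v)=1$, and we may take $\tau=1$, $u=0$, $\wt(f)=0$. Since $3\,a\cdot a\ge(g-2)^2$, the right side of \eqref{scroll} is at least $g(g-2)$. This exceeds $4V=8(g-1)$ if $g\ge10$. If $g=9$, the right side is $(77+3\,a\cdot a)/2$, which exceeds $64$ unless $a=(0,2,2,3)$.

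In this last case $X'\to X$ is an isomorphism away from the curve $\{x_1=x_2=x_3=0\}$. So the hypersurface $X'$ is normal and crepant over $X$, and hence klt. Take $\tau=0$ and $u=(0,1,1,2)$. Each monomial $x^I$ occurring in $f$ has $|I|=3$ and $a\cdot I\ge5$, so $\wt(f)\ge3$. By inversion of adjunction we get $\wt(f)=3$, and $(X',(x_1^2,x_2^2,x_3)^{1/2})$ is not klt. So there is a divisorial valuation $v$ with $v(x_i/x_0)\ge u_i$ and $A(v)\le1$. But \eqref{scroll} gives $S(v)\ge(64+30-21)/64>1$.
\end{proof}

\begin{prop}\label{cdv}
Every singular point of $X$ is cDV.
\end{prop}

\begin{proof}
Let $x$ be a non-cDV point of multiplicity $k$, and let $E$ be the exceptional Cartier divisor of its blow-up. Counting jets gives $\vol(H-tE)\ge V-kt^3$. By Lemma \ref{trig},
\[
h^0(H)=g+2>k+2=\dim\cO_x/\mathfrak m_x^2 .
\]
So there is a non-zero section $s$ of $H$ vanishing to order at least two at $x$. For $1\le t\le2$ we write $H-tE=(2-t)(H-E)+(t-1)(H-2E)$ and find $\vol(H-tE)\ge(2-t)^3(V-k)$. Therefore
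\begin{equation}\label{tail}
\int_0^2\vol(H-tE)\,dt\ \ge\ V+\frac{V-2k}{4}\ \ge\ V .
\end{equation}

A component $E_1$ of $E$ has $A(E_1)=1$ and $\vol(H-tE_1)\ge\vol(H-tE)$. If $E\ne E_1$, this inequality is strict for small $t>0$, because $H-tE$ is ample. K-semistability thus forces $E=E_1$, $k=g-1$, $S(E)=A(E)$, and $\ord_E(s)=2$.

By Theorem \ref{noncdv}, the ring $P=\gr_{\mathfrak m_x}\cO_x$ is now a domain, so $\ord_E$ is the $\mathfrak m_x$-adic order. The degeneration $X_0=\Proj\gr_ER(X,H)$ is a klt Fano variety containing $\Spec P$ as an open subset. It is a limit of the same family of smooth Fano threefolds as $X$. It follows that $E$ is a Du Val del Pezzo surface of degree $k\ge8$ whose anticanonical cone is smoothable. This excludes $\PP^2$ and $\mathbb F_1$ \cite{Sch,Alt}. So $k=8$, $g=9$, and $E$ is a normal quadric surface.

View $\gr_ER(X,H)$ as a subring of $P[a^{\pm1}]$, where $a$ is the class of a section not vanishing at $x$. It contains $a$, $P_1$, and the class $b=q/a$ of $s$, where $0\ne q\in P_2$. The subring $P[a,b]/(ab-q)$ has Hilbert series $(1+7t+7t^2+t^3)/(1-t)^4$, which is that of $R(X,H)$. Hence $X_0$ is a complete intersection of degrees $(2,4)$ in $\PP(1^4,2^2)$, with $-K_{X_0}=\cO(2)$.

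The sheaf $\cO(1)$ is invertible on $X_0$ away from two points. So $-K_{X_0}$ is divisible by two on a general anticanonical surface. Deform this surface to a smooth anticanonical surface $S_t$ in a smoothing $X_t$. Then $K_{X_t}$ is divisible by two in $H^2(S_t,\Z)$. By the Lefschetz theorem, $H^2(X_t,\Z)\to H^2(S_t,\Z)$ is injective with torsion-free cokernel. So $X_t$ has index two and degree $16$. It is a quartic double solid, contrary to our hypothesis.
\end{proof}

\subsection{Curves of singularities}

\begin{lemma}\label{curves}
Let $C\subset\Sing X$ be an irreducible curve whose generic transversal type is not $A_1$. Then this type is $A_{r-1}$ with $r\in\{3,4\}$. Near each point of $C$, the threefold has an equation
\begin{equation}\label{normal}
xy=z^rG'(z,w),\qquad z\nmid G',\quad \mult G'\le1,
\end{equation}
and $C$ is the $w$-axis. In particular $C$ is smooth, and it is a connected component of $\Sing X$.
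\end{lemma}

\begin{proof}
Suppose that at some point of $C$ the equation is $x^2+G(y,z,w)$ with $\mult G\ge3$. Let $G_3$ be the cubic part of $G$. Along $C$ the gradient of $G$ vanishes and its Hessian has rank at most one. Taking leading terms along a branch of $C$, the same holds for $G_3$ at the tangent direction of the branch. After a linear change, $G_3=\lambda y^2w+c(y,z)$. For small $\epsilon>0$, the weights $(3,2+3\epsilon,2,2-6\epsilon)$ in \eqref{weights} bound the volume by
\[
\frac{27}4\cdot\frac{(1-\epsilon)^3}{(1+\frac32\epsilon)(1-3\epsilon)}<\frac{27}4,
\]
a contradiction.

So the equation is $xy=G(z,w)$, and $\mult G\le4$ because $32/5<27/4$. Each branch of $C$ corresponds to a factor of $G$ with exponent at least three. The lemma follows.
\end{proof}

For such a curve let $v$ be the valuation with weights $(r,r,2)$ on $x,y,z$. It is the order along $C$ in the orbifold chart at a general point, and $A(v)=2$. Its graded $\cO_C$-algebra $\mathcal A$ is locally
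\[
\cO_C[x,y,z]/(xy-G'(0,w)z^r).
\]
A graded automorphism of $\C[\xi,\eta]^{\mu_r}$ lifts to a linear map normalizing $\mu_r$, and as $r\ge3$ this map permutes the two axes. So the lines spanned by $x,y,z$ in $\mathcal A$ are independent of coordinates, up to exchanging the first two. They define a line bundle $\cL_z$ on $C$, and line bundles $\cL_x,\cL_y$ on an \'etale cover of degree at most two, whose product descends to $C$.

The equation gives a non-zero map $\cL_x\otimes\cL_y\to\cL_z^{r}$. The generator $dx\wedge dz\wedge dw/x$ identifies $\omega_X|_C$ with $\omega_C\otimes\cL_z$ up to $2$-torsion. Setting $\delta=H\cdot C+2g(C)-2$, we obtain
\begin{equation}\label{degrees}
\deg\cL_z=-\delta,\qquad\deg(\cL_x\otimes\cL_y)\le-r\delta .
\end{equation}

\begin{lemma}\label{lines}
A curve $C$ as in Lemma \ref{curves} is not a line.
\end{lemma}

\begin{proof}
Suppose that it is. Then $\deg\cL_z=1$ and $\deg\cL_x+\deg\cL_y\le r$. We may assume $b:=\deg\cL_y\le\deg\cL_x$. The bundle $(I_C/I_C^2)/\cL_x$ has rank two and degree $b+1$, and its twist by $\cO_C(1)$ is globally generated. So $b\ge-3$, and $\beta:=b/r$ lies in $[-1,\frac12]$.

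The algebra $\mathcal A$ is a direct sum of line bundles indexed by the monomials $\xi^p\eta^q$ with $p\equiv q\pmod r$, where $x=\xi^r$, $y=\eta^r$, $z=\xi\eta$. Such a summand has weight $p+q$ and degree at most $(1-\beta)p+\beta q$. Counting sections of the graded pieces gives
\[
\vol(H-tv)\ \ge\ V-\frac6r\iint_{p,q\ge0,\ p+q\le t}\big(1+(1-\beta)p+\beta q\big)_+\,dp\,dq .
\]
The integral is convex in $\beta$ and symmetric about $\frac12$, so it is largest for $\beta=-1$. Evaluating it there and using $r\ge3$, we get
\[
\vol(H-tv)\ \ge\ V-t^2-\frac{t^3}3-\frac{(t-1)_+^3}9 .
\]
Integration up to $t=2.8$ yields
\[
V\cdot S(v)\ \ge\ 2.8\,V-\frac{2.8^3}{3}-\frac{2.8^4}{12}-\frac{1.8^4}{36}\ >\ 2.8\,V-12.74\ >\ 2V,
\]
as $V\ge16$. This contradicts $A(v)=2$.
\end{proof}

\section{Deformation theory}\label{sec:def}

\begin{proof}[Proof of Theorem \ref{general}]
By Lemma \ref{va}, Proposition \ref{cdv} and Serre duality, it remains to show that $H^1(\Omega^1_X\otimes\omega_X)=0$. As $X$ is a normal local complete intersection, $\Omega^1_X$ is torsion-free, of depth at least two at closed points. So in the sequence
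\[
0\to\Omega^1_X\to\Omega^{[1]}_X\to\cQ\to0
\]
the sheaf $\cQ$ is zero or pure of dimension one.

The complex $\Q_X[3]$ is perverse. Saito's vanishing theorem \cite{Sai90,Sai00} therefore gives $\mathbb H^q(\underline\Omega^p_X\otimes\omega_X)=0$ for $p+q<3$, where $\underline\Omega^p_X$ is the Du Bois complex. Since $\mathcal H^0\underline\Omega^1_X=\Omega^{[1]}_X$ by \cite{HJ}, we get $H^1(\Omega_X^{[1]}\otimes\omega_X)=0$. It now suffices to show that each $\sigma\in H^0(\cQ\otimes\omega_X)$ vanishes at the generic point of every curve $C\subset\Sing X$.

Put $\cT^1=\mathcal Ext^1(\Omega^1_X,\cO_X)$. Since $\Omega_X^{[1]}$ is reflexive, the connecting map
\begin{equation}\label{connecting}
\cT^1\longrightarrow\mathcal Ext^2(\cQ,\cO_X)
\end{equation}
is surjective. It is bijective where $\Omega^{[1]}_X$ is Cohen--Macaulay.

\emph{Case 1: $C$ has type $A_{r-1}$ with $r\ge3$.} Then $C$ is a connected component of $\Sing X$. By duality and \eqref{connecting}, it is enough to show that the summand of $\cT^1$ supported on $C$ has no $H^1$. By \eqref{normal}, modulo a subsheaf of finite length this summand is invertible on the scheme $\{x=y=z^{r-1}=0\}$. So it is filtered with quotients
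\[
(\cL_x\otimes\cL_y)^{-1}\otimes\cL_z^{j},\qquad0\le j\le r-2 .
\]
As $C$ is not a line, $\delta\ge0$ and $\delta>g(C)-1$. By \eqref{degrees}, each quotient has degree at least $2\delta>2g(C)-2$, and so has no $H^1$.

\emph{Case 2: $C$ has type $A_1$.} Let $\nu:\widetilde C\to C$ be the normalization. Vector fields on $X$ preserve $C$, and their restrictions lift to $\widetilde C$ by Seidenberg's theorem. So we have a map
\[
\kappa:\ \Omega^{[1]}_X\xrightarrow{\ d\ }\Omega^{[2]}_X=T_X\otimes\omega_X\longrightarrow\nu_*T_{\widetilde C}\otimes\omega_X .
\]
At a general point of $C$ write $X=\C^2_{\xi,\eta}/\{\pm1\}\times\C$. There $\kappa(\alpha)$ is the coefficient of $d\xi\wedge d\eta$ in $d\alpha$ along $C$, and $\cQ$ is the free $\cO_C$-module on $\xi\,d\eta-\eta\,d\xi$. Hence $\kappa$ is $\cO_X$-linear, kills $\Omega^1_X$, and is injective on $\cQ$ at such points. The first two properties hold everywhere, because the target is torsion-free on $C$.

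Suppose that $\sigma$ is non-zero at the generic point of $C$. Then $\kappa(\sigma)$ is a non-zero section of a line bundle of degree $2-2g(\widetilde C)-2H\cdot C$. So $C$ is a line and $\kappa(\sigma)$ vanishes nowhere. Thus at each point of $C$ some local vector field on $X$ is non-zero, and $X\simeq A_1\times\C$ near every point of $C$. There $\cQ\otimes\omega_X\simeq\cO_C$, so \eqref{connecting} gives $\cT^1\simeq\omega_C$, which has no sections.

This is incompatible with the existence of a smoothing. Suppose that a one-parameter deformation is locally trivial along $C$ modulo $t^n$. Modulo $t^{n+1}$, local trivializations then define local sections of $\cT^1$. These do not depend on the trivializations, since in characteristic zero infinitesimal automorphisms of a trivial deformation lift to all orders. They glue, and therefore vanish. By induction the deformation is formally locally trivial along $C$, so its nearby fibres are singular. This contradiction completes the proof.
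\end{proof}

\section{The boundary of K-moduli}\label{sec:bdry}

\subsection{Purity}
Let $\mathbb G$ be the Grassmannian of linear subspaces of codimension $\dim\Sigma_g-3$ in the span of $\Sigma_g$. Let $U\subset\mathbb G$ parametrize the smooth transverse sections.

\begin{lemma}\label{disc}
For $7\le g\le10$, the complement $\mathbb G\setminus U$ is an irreducible divisor whose general member is one-nodal and factorial. In particular $U$ is affine.
\end{lemma}

\begin{proof}
The subspaces that meet $\Sigma_g$ non-transversally at a given point form a Schubert variety. Hence $\mathbb G\setminus U$ is irreducible. A general line in $\mathbb G$ is a Lefschetz pencil on a smooth fourfold section $W$, with a K3 surface as base locus. The odd cohomology of $W$ vanishes, so $\chi(W)>0$. If all members $X_t$ of the pencil were smooth, we would have $\chi(W)+24=2\chi(X_t)\le8$, which is impossible. So $\mathbb G\setminus U$ is a divisor with one-nodal general member. The vanishing cycles of the pencil are conjugate and span $H_3(X_t,\Q)\ne0$, so they are non-zero.
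\end{proof}

\begin{prop}\label{purity}
For $7\le g\le10$, the boundary of $\sM^K_g$ has pure codimension one.
\end{prop}

\begin{proof}
Fix a sufficiently divisible $m$. Let $B$ be the open subset of the Hilbert scheme of $\PP^N$ that parametrizes smooth prime Fano threefolds of genus $g$ embedded by $|mH|$. It is smooth, because Fano manifolds have $H^2(T)=0$.

Let $P\to U$ be the $\mathrm{PGL}_{N+1}$-torsor of projective bases of $H^0(mH)$. It is irreducible, and it is affine by Lemma \ref{disc}. By Theorem \ref{mukai}, the natural map $P\to B$ is surjective and its fibres are the $G_g$-orbits. So all orbits are closed, and $P/\!/G_g\to B$ is bijective. By Zariski's main theorem it is an isomorphism, and $B$ is affine.

It follows that the complement of $B$ in its closure $\overline B$ has pure codimension one. The stack $\sM^K_g$ is the quotient of an open subset of $\overline B$ by $\mathrm{PGL}_{N+1}$, and its boundary is the trace of $\overline B\setminus B$.
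\end{proof}

\subsection{General members of boundary divisors}
From now on $g\in\{9,10\}$. Let $h=12-g$ be the Hodge number $h^{1,2}$ of a smooth member. By Theorem \ref{general}, all small deformations of a member of $\sM^K_g$ lie in $\sM^K_g$. Line bundles on a member extend to its smoothing, so its Picard group is $\Z\cdot H$.

\begin{lemma}\label{ranktwo}
Let $\Delta$ be a boundary component whose very general member is not both terminal and $\Q$-factorial. Then some member of $\Delta$ has a projective crepant resolution $Y$ with $\rho(Y)=2$ and $h^{1,2}(Y)=h$. Moreover, every curve in the singular locus of this member is a line of type $A_1$.
\end{lemma}

\begin{proof}
Spread out a $\Q$-factorial terminalization of the geometric generic member of $\Delta$, and let $Y_0\to X_0$ be a very general fibre. Then $\rho(Y_0)\ge2$, and $\Delta$ is the only boundary component through $X_0$.

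By Theorem \ref{weak}(1), the moduli stack of weak Fano threefolds is smooth at $Y_0$. Taking anticanonical models gives a representable morphism from a connected open neighbourhood $\mathscr W$ of $Y_0$ to $\sM^K_g$. Deformations of $Y_0$ have Picard rank at least two, so their anticanonical models are singular. Hence $\mathscr W$ maps into $\Delta$, and it dominates $\Delta$ by construction.

Let $Y$ be very general in $\mathscr W$, with anticanonical model $\pi:Y\to X$. Then $Y$ is smooth, and it is semi-Fano because $X$ is cDV. Proposition \ref{purity} and \eqref{moduli} give
\begin{equation}\label{count}
h+17-g=\dim\Delta\le\dim\mathscr W=h^{1,2}(Y)-\rho(Y)+19-g .
\end{equation}

Suppose that $C\subset\Sing X$ is a curve of degree at least two. A very general $S\in|-K_Y|$ then contains two disjoint $(-2)$-curves $e_1,e_2$ that lie over different points of $C$ and belong to the same family in $Y$. The non-zero class $e_1-e_2$ is orthogonal to $\Pic Y$, contradicting Theorem \ref{weak}(2). So all curves in $\Sing X$ are lines, of type $A_1$ by Lemma \ref{lines}.

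In particular, every surface in the exceptional locus $Z$ of $\pi$ is rational. So $H^3(Z,\Q)$ has no part of weight three, and $H^3(Y,\Q)\to H^3(Z,\Q)$ is zero. By the Mayer--Vietoris sequence, $\pi^*:H^3(X,\Q)\to H^3(Y,\Q)$ is surjective. Thus the cup product form on $H^3(X,\Q)$ has rank $b_3(Y)$. This form is also pulled back from $H^3(X_t,\Q)$ under specialization to a smoothing $X_t$. Hence $h^{1,2}(Y)\le h$. Together with \eqref{count} and $\rho(Y)\ge2$, this proves the lemma.
\end{proof}

\begin{lemma}\label{small}
In Lemma \ref{ranktwo}, the anticanonical model $X$ of $Y$ is one-nodal.
\end{lemma}

\begin{proof}
Suppose that $\pi:Y\to X$ contracts a divisor $E$. Its image is a line of type $A_1$, so $H^2\cdot E=0$ and $H\cdot E^2=-2$. A general fibre $e$ of $E$ has $E\cdot e=-2$ and $H\cdot e=0$.

The class $H$ is primitive in $\Pic Y$, since a root of it would descend to $X$. Also $H\cdot D^2$ is an even integer for all $D\in\Pic Y$. Intersecting with $e$, we see that there are two possibilities:
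\begin{itemize}
\item[(a)] $\Pic Y=\Z H\oplus\Z E$, and all the numbers $H^2\cdot D$ are divisible by $V$;
\item[(b)] $V=18$, $\Pic Y=\Z H\oplus\Z\frac{H+E}2$, and all the numbers $H^2\cdot D$ are divisible by $9$.
\end{itemize}

We apply Mori's classification \cite{Mori} to the other extremal ray of $Y$. A divisor $D$ contracted to a point has $0<H^2\cdot D\le4$, which is impossible. A fibre $D$ of a del Pezzo fibration has $0<H^2\cdot D\le9$. For a conic bundle over $\PP^2$ with discriminant of degree $d$, the preimage $D$ of a line has $H^2\cdot D=12-d>0$. So in these two cases $Y$ is a $\PP^2$-bundle or $d=3$. Either way $h^{1,2}(Y)=0\ne h$.

Hence $Y$ is the blow-up of a smooth curve $\Gamma$ in a smooth Fano threefold $W$ of Picard rank one, and $g(\Gamma)\le h$. Let $i\le4$ be the index of $W$, and let $M=\alpha H+\beta E$ be the pull-back of its ample generator. The exceptional divisor is $D=iM-H$, and $H,M$ form a basis of $\Pic Y$. We have $i\alpha>1$ because $H^2\cdot D>0$, and
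\[
2g(\Gamma)-2=H\cdot D^2=(i\alpha-1)^2V-2i^2\beta^2 .
\]
In case (a), $\beta=\pm1$ and $\alpha\in\Z$. The right side is then at least $8$, so $g(\Gamma)\ge5>h$. In case (b), $\beta=\pm\frac12$ and $c=2\alpha$ is odd. The inequality $g(\Gamma)\le2$ becomes $9(ic-2)^2\le4+i^2$, which forces $i=3$ and $c=1$. Then $W$ is a quadric and $g(\Gamma)=1$, so $h^{1,2}(Y)=1\ne h$.

Therefore $\pi$ is small. Let $n\ge1$ be the number of exceptional curves, and let $\mu\ge1$ be the sum of the Milnor numbers of $X$. For a smoothing $X_t$ we have
\[
n+\mu=\chi(Y)-\chi(X_t)=(6-2h)-(4-2h)=2 .
\]
So $\mu=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) follows from Theorem \ref{general}, and purity is Proposition \ref{purity}. Let $\Delta$ be a boundary component. If its very general member $X$ is terminal and $\Q$-factorial, then $X$ is factorial \cite[Lemma 5.1]{Kaw}. By Theorem \ref{mukai} and Lemma \ref{disc}, $X$ is a limit of one-nodal linear sections of $\Sigma_g$. These lie in $\Delta$, the only boundary component through $X$. Otherwise, $\Delta$ has a one-nodal member by Lemmas \ref{ranktwo} and \ref{small}. Being one-nodal is an open condition on the boundary, so (2) follows.

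The factorial one-nodal threefolds form one irreducible family, by Theorem \ref{mukai} and Lemma \ref{disc}. For (3) it remains to show that this family meets $\sM^K_g$. Take a degeneration to one of its members, with smooth K-semistable general fibre. Its monodromy on $H^3$ has infinite order. After a finite base change it has a K-semistable filling $X'$, whose Kuranishi space is a ball. The fundamental group of the complement of the discriminant in this ball is generated by meridians. A meridian around a non-factorial component acts trivially on $H^3(X_t,\Q)$. So the factorial component passes through $X'$.
\end{proof}

\subsection{The ring of CM sections}

\begin{proof}[Proof of Theorem \ref{proj}]
The stack $\sN_g$ is smooth \cite{Nam} and irreducible. By Theorem \ref{main}, the complement of $\sN_g\cap\sM^K_g$ in the smooth stack $\sM^K_g$ has codimension at least two. So there are inclusions
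\[
H^0(\sN_g,\lambda_{\rm CM}^{\otimes m})\subset H^0(\sM^K_g,\lambda_{\rm CM}^{\otimes m}).
\]
By ampleness of the CM line bundle, it suffices to show that they are equalities. Regularity of a rational section on $\sN_g$ can be tested on families $\mathcal X$ over discrete valuation rings with K-semistable generic fibre. After a finite extension, that fibre also has a K-semistable filling $\mathcal X'$. We need the inclusion of lattices $\lambda_{\rm CM}(\mathcal X')\subset\lambda_{\rm CM}(\mathcal X)$. This is the CM minimization property (cf.\ \cite{Hat}), and we recall the argument.

Let $t$ be a uniformizer, and let $X,X'$ be the special fibres. For large $l$, choose a basis $s_1,\dots,s_{N_l}$ of $H^0(\mathcal X',-lK)$ such that the $t^{-c_j}s_j$ form a basis of $H^0(\mathcal X,-lK)$. Put
\[
\bar c_l=\frac{\sum c_j}{lN_l},\qquad
\mathcal D_l=\frac{\sum\operatorname{div}_{\mathcal X'}(s_j)}{lN_l},\qquad
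a=A_{\mathcal X',X'}(\ord_X).
\]
Then $\ord_X(\mathcal D_l)=a+\bar c_l$, and $\mathcal D_l|_{X'}$ is a basis type divisor. By K-semistability and inversion of adjunction, there are numbers $\delta_l\to1$ such that $(\mathcal X',X'+\delta_l\mathcal D_l)$ is log canonical. So $a\ge\delta_l(a+\bar c_l)$, and $\lim\bar c_l\le0$. The leading term of the Knudsen--Mumford expansion of $\det H^0(-lK)$ is $-\frac{l^4}{24}\lambda_{\rm CM}$, so this inequality is the required inclusion.
\end{proof}

\end{document}
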